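\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\DTC}{\mathrm{DTC}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\dbar}{\overline{d_n}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sharp decompositions of measures on product spaces into near-products}
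\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Austin showed that a Gibbs measure on a product space is a low-entropy mixture of near-product measures, provided the discrete gradients of its potential have small covering numbers.

We remove this hypothesis and determine when the conclusion holds. Any measure is a mixture in which both the mutual information and the average Kullback--Leibler divergence of the terms from product measures are equal to its dual total correlation. Neither constant can be lowered. Up to universal constants, the least possible sum of these two quantities is the mutual information between a random half of the coordinates and the other half.

For Gibbs measures we also find the optimal trade-off between entropy and accuracy in terms of the Gaussian or Rademacher width of the gradients. In Gauss space, our decomposition answers a question of Eldan, Lehec and Shenfeld on the stability of the logarithmic Sobolev inequality. The main constructions use only resampling of coordinates.
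\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K=K_1\times\dots\times K_n$ is a product of nonempty Polish spaces, $\lambda=\lambda_1\times\dots\times\lambda_n$ is a product of Borel probability measures, and $\mu$ is a probability measure on $K$ with $\rD(\mu\,\|\,\lambda)<\infty$. Here $\rD$ is Kullback--Leibler divergence. We let $X=(X_1,\dots,X_n)$ have law $\mu$. Logarithms are natural, and $C$, $c$ are positive universal constants which may change from line to line.

The motivating examples are the Gibbs measures
\begin{equation}\label{eq:Gibbs}
\mu(\dd x)\ \propto\ \re^{f(x)}\lambda(\dd x)
\end{equation}
of bounded continuous potentials $f$. Fix points $\ast_i\in K_i$. Let $\partial_if(x,a)$ be the change in $f(x)$ when the $i^{\mathrm{th}}$ coordinate moves from $\ast_i$ to $a$, and define the \textbf{discrete gradient} by $\nabla f(x,y):=\sum_i\partial_if(x,y_i)$. A function $g(y)=\sum_ig_i(y_i)$ with bounded measurable summands is \textbf{additively separable}. Its Gibbs measure is a product, which we denote by $\xi_g$.

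Suppose that $\cP$ is a finite partition of $K$, and that the gradients at any two points of the same part differ uniformly by less than $\delta n$. Austin~\cite[Theorem A]{Aus19} proved that then
\begin{equation}\label{eq:Austin}
\DTC(\mu)<\rH_\mu(\cP)+\delta n,
\end{equation}
and that the conditioned measures $\mu_{|P}$, $P\in\cP$, have average divergence less than $\rH_\mu(\cP)+\delta n$ from product measures of the form $\xi_{\nabla f(y,\,\cdot\,)}$. The quantity $\DTC$ is Han's dual total correlation, recalled in Subsection~\ref{subs:ent}. This paper asks when a conclusion of this kind holds, and with what bounds.

A \textbf{decomposition} of $\mu$ consists of a mixture $\mu=\int\mu_y\,\nu(\dd y)$ over a standard Borel space and a measurable family of product measures $\xi_y$ on $K$. We realize it by a pair $(X,Y)$ in which $Y\sim\nu$ and $\mu_y$ is the law of $X$ given $Y=y$. Its \textbf{information} and \textbf{error} are
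\[\rI:=\rI(X;Y)\qquad\hbox{and}\qquad\Err:=\int\rD(\mu_y\,\|\,\xi_y)\,\nu(\dd y).\]
If the mixture comes from conditioning on a partition $\cP$, then $\rI=\rH_\mu(\cP)$. Give each $K_i$ a compatible complete metric bounded by $1$, and let $\dbar$ be the transportation metric over the average of these metrics. Marton's inequality $\dbar(\mu',\xi)^2\le\rD(\mu'\,\|\,\xi)/2n$, valid for product measures $\xi$~\cite{Mar86,Mar96}, shows that every decomposition satisfies
\begin{equation}\label{eq:Marton}
\int\dbar(\mu_y,\xi_y)\,\nu(\dd y)\le\sqrt{\Err/2n}.
\end{equation}

Our first theorem needs no assumption on gradients, and $\mu$ need not be of the form~\eqref{eq:Gibbs}.

\begin{thm*}[A]
The measure $\mu$ has a decomposition with
\[\rI=\Err=\DTC(\mu).\]
Both constants are optimal: if $\alpha,\beta<\infty$, and every measure on every cube $\{-1,1\}^n$ has a decomposition with $\rI\le\alpha\,\DTC$ and $\Err\le\beta\,\DTC$, then $\alpha\ge1$ and $\beta\ge1$.
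\end{thm*}

So the inequality~\eqref{eq:Austin} alone already implies Austin's bound on the error, and hence his transportation bound, for a mixture with information less than $\rH_\mu(\cP)+\delta n$. Our mixture does not come from a partition, but it can be turned into one at a logarithmic cost.

\begin{cor*}[A$'$]
There are a countable measurable partition $\cP$ of $K$ and product measures $\xi_P$ such that
\[\rH_\mu(\cP)+\sum_{P\in\cP}\mu(P)\,\rD(\mu_{|P}\,\|\,\xi_P)\le2\,\DTC(\mu)+2\log\big(1+\DTC(\mu)\big)+8.\]
\end{cor*}

Small DTC is sufficient for a good decomposition, but not necessary. The uniform measure on binary strings of even weight has DTC equal to $(n-1)\log2$, yet it has divergence only $\log2$ from a product. To obtain a condition that is also necessary, let $S_p$ be a random subset of $[n]$ that contains each index independently with probability $p$. Define the \textbf{Shearer deficit}
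\[\Sh_p(\mu):=\E_{S_p}\rH(X_{S_p})-p\,\rH(X),\]
where the entropies are taken relative to $\lambda$. This is the gap in an instance of Shearer's inequality. In particular, $2\,\Sh_{1/2}(\mu)$ is the average of $\rI(X_A;X_{[n]\setminus A})$ over all $A\subseteq[n]$.

\begin{thm*}[B]
For $0<p<1$, let $\Theta_p(\mu)$ be the infimum of $(1-p)\,\rI+p\,\Err$ over all decompositions of $\mu$. Then
\[\Sh_p(\mu)\le\Theta_p(\mu)\le
\begin{cases}5\,\Sh_p(\mu)&\hbox{if }p\le1/2,\\[2pt]
\dfrac{3}{1-p}\,\Sh_p(\mu)&\hbox{if }p\ge1/2.\end{cases}\]
For each $p$, the ratio $\Theta_p/\Sh_p$ can come arbitrarily close to $1/(1-p)$ or exceed it, so the dependence on $p$ is of the right order.
\end{thm*}

Thus $\mu$ is a low-information mixture of near-products if and only if a random half of its coordinates shares little information with the other half. The constants depend neither on $n$ nor on the alphabets. Smaller values of $p$ describe what can be achieved when information is more expensive than error.

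We now return to the Gibbs measure~\eqref{eq:Gibbs}. For a bounded set $V$ in a Euclidean space, let $\GW(V)$ and $\RW(V)$ be the values of $\E\sup_{v\in V}\langle v,N\rangle$ when $N$ has independent standard Gaussian and uniform $\pm1$ entries, respectively. Suppose that there are bounded measurable maps $\phi_i:K_i\to\R^d$ and $v=(v_1,\dots,v_n):K\to(\R^d)^n$ such that
\begin{equation}\label{eq:features}
\partial_if(x,a)=\langle v_i(x),\phi_i(a)-\phi_i(\ast_i)\rangle,
\end{equation}
and put $V:=v(K)$. We consider two cases:
\begin{itemize}
\item[(G)] each $\phi_i$ takes values in the Euclidean unit ball, and $W:=\GW(V)$;
\item[(R)] each $\phi_i$ takes values in the unit ball of $\ell_1^d$, and $W:=\RW(V)$.
\end{itemize}
Both cases apply to every potential over finite alphabets: map the letters to distinct basis vectors. On $\{-1,1\}^n$ we take $\phi_i(a)=a$, and then $V$ is the usual set of discrete gradients.

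\begin{thm*}[C]
In either case the following hold.
\begin{enumerate}
\item[a)] $\DTC(\mu)\le3W$.
\item[b)] For every $h>0$ there are a partition $\cP$ of $K$ into at most $\re^h$ parts and additively separable functions $g_P$ such that
\[\sum_{P\in\cP}\mu(P)\,\rD(\mu_{|P}\,\|\,\xi_{g_P})\le C\Big(W+\frac{W^2}{h}\Big).\]
In particular, if $W\le\gamma n$ and $h=\eps n$, then the average of $\dbar(\mu_{|P},\xi_{g_P})$ is at most $C(\sqrt\gamma+\gamma/\sqrt\eps)$.
\item[c)] For any $0<\gamma\le1$ and $0<\eps\le c$, there are arbitrarily large $n$ and potentials on $\{-1,1\}^n$, with $\lambda$ uniform and $\GW(V\cup\{0\})\le\gamma n$, such that every decomposition with $\rI\le\eps n$ satisfies
\[\int\dbar(\mu_y,\xi_y)\,\nu(\dd y)\ge c\min\Big\{1,\sqrt\gamma+\frac{\gamma}{\sqrt\eps}\Big\}\quad\hbox{and}\quad\Err\ge cn\min\Big\{1,\gamma+\frac{\gamma^2}{\eps}\Big\}.\]
\end{enumerate}
\end{thm*}

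In part (c) the cube carries the normalized Hamming metric. Since $\RW\le\sqrt{\pi/2}\,\GW$, this part shows that (b) is optimal for both widths.

Our last theorem is the counterpart of Theorem A in Gauss space. Let $\cG_m$ be the Gaussian measure on $\R^d$ with mean $m$ and identity covariance, and let $\cG:=\cG_0$. If $\mu$ is a probability measure on $\R^d$ whose relative Fisher information $J:=\int|\nabla\log(\dd\mu/\dd\cG)|^2\,\dd\mu$ is finite, let
\[\df(\mu):=J/2-\rD(\mu\,\|\,\cG)\]
be its deficit in the logarithmic Sobolev inequality~\cite{Gro75}.

\begin{thm*}[D]
For any such $\mu$ there is a discrete probability measure $\pi$ on $\R^d$ such that
\[\rH(\pi)\le C\,\df(\mu),\qquad\rD(\mu\,\|\,\pi\ast\cG)\le C\,\df(\mu)\qquad\hbox{and}\qquad\mathrm{W}_2^2(\mu,\pi\ast\cG)\le C\,\df(\mu),\]
where $\rH(\pi)$ is Shannon entropy and $\mathrm{W}_2$ is the quadratic Wasserstein distance.
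\end{thm*}

Section~\ref{sec:princs} collects some facts from information theory, and Sections~\ref{sec:A}--\ref{sec:D} prove Theorems A--D in turn. Section~\ref{sec:Z} applies the method of Section~\ref{sec:C} to partition functions. We do not know the best constants in Theorems B--D, nor whether the additive constant in Corollary A$'$ can be traded for a larger multiplicative one.

\subsection*{Some further comparison with previous works}

The closest precedent for Theorem A is Austin's later paper~\cite{Aus20}. It shows that if $\DTC(\mu)\le r^3n$, then $\mu$ is a mixture with information at most $\DTC(\mu)$ whose terms lie within average $\dbar$-distance $2r$ of products. Theorem A and~\eqref{eq:Marton} replace $r^3$ by $r^2$, with no dependence on the alphabets, and they strengthen the approximation from transportation to divergence. The exponent $2$ is optimal, by parts (a) and (c) of Theorem C. The proof in~\cite{Aus20} conditions on a subset of the coordinates, in the manner of the pinning lemma~\cite{Mon08}. See~\cite{Eld20,EAM21} for related decompositions which control covariances.

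For $n=2$, the least information at a given error is the relaxed Wyner common information~\cite{GS20}. Averaged entropies of subsets go back to Han~\cite{Han78}, and have recently been used to analyze masked diffusion models~\cite{CCL25,Wai26}. The cases of equality in Shearer-type inequalities are studied in~\cite{JKCP26}. Theorem B may be read as a stability theorem for one family of these inequalities.

Gradient complexity was introduced by Chatterjee and Dembo~\cite{CD16}. On the cube, with Gaussian width $\gamma n$ and information $O(\eps n)$, Eldan~\cite{Eld18} obtained transportation distance $O(\sqrt{\gamma/\eps})$ for most terms of a mixture. His terms are tilts of $\mu$, a feature which ours lack. Austin~\cite[Subsection 3.3]{Aus19} obtained $O(\sqrt{\gamma/\sqrt\eps})$ for $\eps\le\gamma^{2/3}$, and asked whether anything can be gained by taking $\eps>\gamma^{2/3}$. Theorem C identifies the optimal bound. It reaches order $\sqrt\gamma$ already at $\eps=\gamma$, and it does not improve further while $\eps\le c$. On the cube, part (a) of Theorem C is due, with an unspecified constant, to Augeri~\cite{Aug21}, who states it as a reverse logarithmic Sobolev inequality. Combined with~\cite{Aus20}, her result gives distance $O(\gamma^{1/3})$.

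Eldan, Lehec and Shenfeld~\cite[Subsection 1.4]{ELS20} proved that $\mathrm{W}_2^3(\mu,\nu\ast\cG)\le15\sqrt d\,\df(\mu)$ for some measure $\nu$. They asked whether the first and third bounds in Theorem D can be achieved, and raised the possibility of the second. We are not aware of an earlier answer. In the other direction, they showed that $\df(\pi\ast\cG)\le\rH(\pi)$.

\section{Principles from information theory}\label{sec:princs}

We use freely the chain rule, data processing, the convexity of divergence, and Pinsker's inequality. We also use Gibbs' variational inequality
\begin{equation}\label{eq:DV}
\int\psi\,\dd\nu\le\rD(\nu\,\|\,\nu')+\log\int\re^\psi\,\dd\nu',
\end{equation}
valid for probability measures $\nu,\nu'$ and any $\nu$-integrable function $\psi$.

\subsection{Entropies relative to $\lambda$}\label{subs:ent}

For $S\subseteq[n]$, let $\mu_S$ and $\lambda_S$ be the marginals on the coordinates in $S$, and put $\rH(X_S):=-\rD(\mu_S\,\|\,\lambda_S)$. This is finite, and the logarithm of $\dd\mu_S/\dd\lambda_S$ is $\mu_S$-integrable. If $\rI(X_S;Y)<\infty$, put $\rH(X_S\,|\,Y):=\rH(X_S)-\rI(X_S;Y)$. These entropies satisfy the chain rule, are subadditive, and decrease under conditioning. We write $X_{-i}$, $X_{<i}$ and $X_{>i}$ with the obvious meanings. The total correlation and the dual total correlation are
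\[\TC(\mu)=\sum_i\rH(X_i)-\rH(X),\qquad\DTC(\mu)=\rH(X)-\sum_i\rH(X_i\,|\,X_{-i}).\]
By~\cite[Proposition 6.1]{Aus20}, these agree with the usual definitions by quantization. They do not depend on $\lambda$, and neither does $\Sh_p$.

The assumption $\rD(\mu\,\|\,\lambda)<\infty$ loses nothing. Indeed, the divergence of $\mu$ from the product of its marginals is at most $\sum_i\rI(X_i;X_{-i})$. Each summand here is at most $\DTC(\mu)$, and at most $\rI+\Err$ for any decomposition.

\subsection{A formula for the error}

The following lemma extends the modified chain rule in~\cite[Lemma 2.1]{Aus19} from partitions to mixtures.

\begin{lem}\label{lem:err}
Consider a decomposition with $\rI<\infty$. If $\xi_y$ has density $q_y$ with respect to $\lambda$, and $\log q_Y(X)$ is integrable, then
\[\Err=\rI-\rH(X)-\E\log q_Y(X).\]
\end{lem}

\begin{proof}
Almost surely $q_Y(X)>0$, so $\mu_Y\ll\xi_Y$ and
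\[\log\frac{\dd\mu_Y}{\dd\xi_Y}(X)=\log\frac{\dd\mu_Y}{\dd\mu}(X)+\log\frac{\dd\mu}{\dd\lambda}(X)-\log q_Y(X).\]
Take expectations.
\end{proof}

In the other direction, among all products the one with least divergence from $\mu_y$ is the product of its marginals. So any decomposition with $\rI<\infty$ satisfies
\begin{equation}\label{eq:TC}
\Err\ge\sum_i\rH(X_i\,|\,Y)-\rH(X\,|\,Y).
\end{equation}

\subsection{From mixtures to partitions}

We need the strong functional representation lemma of Li and El Gamal~\cite[Theorem 1]{LE18}, converted here from bits to nats.

\begin{prop}\label{prop:SFRL}
Let $X$ and $Y$ take values in Polish spaces, with $\rI:=\rI(X;Y)<\infty$. There are a random variable $Z$ independent of $X$ and a measurable map $\tau$ such that $(X,\tau(X,Z))$ has the law of $(X,Y)$, the variable $\tau(X,z)$ is discrete for almost every $z$, and its Shannon entropy has average over $z$ at most $\rI+\log(1+\rI)+4$.
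\end{prop}

\begin{lem}\label{lem:part}
Given a decomposition with finite information $\rI$ and error $\Err$, and given $0<p<1$, there are a countable partition $\cP$ and product measures $\xi_P$ such that
\[(1-p)\,\rH_\mu(\cP)+p\sum_P\mu(P)\,\rD(\mu_{|P}\,\|\,\xi_P)\le(1-p)\,\rI+p\,\Err+\log(1+\rI)+4.\]
\end{lem}

\begin{proof}
Write $Y=\tau(X,Z)$ as in Proposition~\ref{prop:SFRL}. For each $z$, partition $K$ into the level sets of $\tau(\,\cdot\,,z)$, and attach $\xi_y$ to the level set of $y$. Let $\overline H$ be the average entropy of these partitions. Then $\overline H=\rI(X;Y,Z)$, so $\rI(X;Z\,|\,Y)=\overline H-\rI$. The conditioned measures are the laws of $X$ given $(Y,Z)$, so by the chain rule the average error is $\Err+\overline H-\rI$. Hence the left-hand side of the desired inequality has average $\overline H+p(\Err-\rI)$, and some $z$ does at least this well.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

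The idea is to run one sweep of the Gibbs sampler from $X$ and call the result $Y$. Just before coordinate $i$ is updated, the current state contains both the old value $X_i$ and the new values $Y_{<i}$, and it still has law $\mu$. So $Y_{<i}$ predicts $X_i$ exactly as well as $X_{<i}$ does. A product measure built from $Y$ can therefore imitate the chain rule for $\mu$.

Formally, let $X^{(0)}:=X$. For $i=1,\dots,n$, obtain $X^{(i)}$ from $X^{(i-1)}$ by resampling the $i^{\mathrm{th}}$ coordinate from its conditional law under $\mu$ given the others. Put $Y:=X^{(n)}$, so that $X^{(i)}=(Y_{\le i},X_{>i})$. Each $X^{(i)}$ has law $\mu$.

\begin{lem}\label{lem:sweep}
We have $\rI(X;Y)=\DTC(\mu)$. For each $i$, the pair $(Y_{<i},X_i)$ has the same law as $(X_{<i},X_i)$.
\end{lem}

\begin{proof}
The second assertion holds because $X^{(i-1)}\sim\mu$. For the first, let $\rho:=\dd\mu/\dd\lambda$, and let $\rho_i(x_i\,|\,x_{-i})$ be the conditional density of the $i^{\mathrm{th}}$ coordinate with respect to $\lambda_i$. The density of $(X,Y)$ with respect to $\lambda\times\lambda$ is
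\[\rho(x)\prod_i\rho_i(y_i\,|\,y_{<i},x_{>i}).\]
Since $Y\sim\mu$, we have $\rho(Y)>0$ almost surely. So the law of $(X,Y)$ is absolutely continuous with respect to $\mu\times\mu$, and
\[\rI(X;Y)=\sum_i\E\log\rho_i\big(X^{(i)}_i\,\big|\,X^{(i)}_{-i}\big)-\E\log\rho(Y)=-\sum_i\rH(X_i\,|\,X_{-i})+\rH(X).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem A: existence]
Let $\sigma_i(x_i\,|\,x_{<i})$ be the conditional density of $X_i$ given $X_{<i}$. Let $\xi_y$ be the product measure with density $q_y(x):=\prod_i\sigma_i(x_i\,|\,y_{<i})$. By Lemma~\ref{lem:sweep},
\[\E\log q_Y(X)=\sum_i\E\log\sigma_i(X_i\,|\,X_{<i})=-\rH(X),\]
and all terms are integrable. Lemma~\ref{lem:err} now gives $\Err=\rI=\DTC(\mu)$.
\end{proof}

Corollary A$'$ follows by applying Lemma~\ref{lem:part} with $p=1/2$.

\subsection{Optimality of the constants}\label{subs:opt}

First let $X_1=\dots=X_n$ be a uniform sign, with $n\ge2$. Then $\DTC(\mu)=\log2$, and~\eqref{eq:TC} gives
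\[\Err\ge(n-1)(\log2-\rI).\]
Letting $n\to\infty$ rules out any $\alpha<1$.

Next let $X_1,X_2$ be uniform signs with small correlation $r>0$. Then $\DTC(\mu)=\rI(X_1;X_2)=r^2/2+O(r^4)$. For any decomposition, Pinsker's inequality gives $\E\,\E[X_i\,|\,Y]^2\le2\,\rI$, and therefore
\[\E\,\mathrm{Cov}(X_1,X_2\,|\,Y)=r-\E\big[\E[X_1\,|\,Y]\,\E[X_2\,|\,Y]\big]\ge r-2\,\rI.\]
The total variation distance between $\mu_Y$ and the product of its marginals is $\frac12|\mathrm{Cov}(X_1,X_2\,|\,Y)|$. By Pinsker's and Jensen's inequalities,
\begin{equation}\label{eq:bits}
\Err\ge\tfrac12(r-2\,\rI)_+^2.
\end{equation}
If $\rI\le\alpha\,\DTC(\mu)$ for a fixed $\alpha$, the right-hand side is $(1-o(1))\DTC(\mu)$ as $r\to0$. This rules out any $\beta<1$, and completes the proof of Theorem A. \qed

\section{Proof of Theorem B}\label{sec:B}

Let $F(p):=\E_{S_p}\rH(X_{S_p})$ and $G(p):=F(p)-pF(1)=\Sh_p(\mu)$. These are polynomials in $p$, and differentiating gives
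\begin{equation}\label{eq:Fprime}
F'(p)=\sum_i\E_{S_p}\rH\big(X_i\,\big|\,X_{S_p\setminus\{i\}}\big).
\end{equation}
This is non-increasing, because the sets $S_p$ can be coupled to increase with $p$. So $G$ is concave, and $G(0)=G(1)=0$. Also $G'(0)=\TC(\mu)$ and $G'(1)=-\DTC(\mu)$, so
\[\Sh_p(\mu)\le\min\{p\,\TC(\mu),\ (1-p)\,\DTC(\mu)\}.\]
The deficit can be far smaller than both of these bounds. For example, take the product of the even-weight measure on $n/2$ bits with the law of $n/2$ equal uniform bits. Its TC and DTC are of order $n$, while $\Sh_{1/2}\le\log2$.

\begin{proof}[Proof of Theorem B]
\emph{The lower bound.} Consider a decomposition with $\rI<\infty$. For any $S$ we have $\rH(X_S)\le\rI+\sum_{i\in S}\rH(X_i\,|\,Y)$, while $\rH(X)=\rI+\rH(X\,|\,Y)$. Averaging over $S=S_p$ and using~\eqref{eq:TC} gives
\[G(p)\le(1-p)\,\rI+p\Big(\sum_i\rH(X_i\,|\,Y)-\rH(X\,|\,Y)\Big)\le(1-p)\,\rI+p\,\Err.\]

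\emph{The upper bound for $p\le1/2$.} Independently of $X$, choose a uniformly random set $A\subseteq[n]$ and let $B:=[n]\setminus A$. Mark each index independently with probability $2p$, and let $S\subseteq A$ and $T\subseteq B$ be the sets of marked indices. Given these sets and $X$, draw independently
\begin{itemize}
\item $U$ from the conditional law of $X_S$ given the observed value of $X_B$, and
\item $U'$ from the conditional law of $X_T$ given the observed value of $X_A$.
\end{itemize}
Let $Y:=(A,S,T,U,U')$. With the sets fixed, $(U,X_B)$ has the law of $(X_S,X_B)$, and $\rI(X;U)=\rI(X_S;X_B)$. The same holds for $U'$, $T$ and $A$. Since $U$ and $U'$ are conditionally independent given $X$, we have $\rI(X;U,U')\le\rI(X;U)+\rI(X;U')$.

The sets $S$, $B$ and $S\cup B$ are distributed as $S_p$, $S_{1/2}$ and $S_{p+1/2}$, respectively. So averaging over the sets gives
\[\rI(X;Y)\le2\big(G(p)+G(1/2)-G(p+1/2)\big).\]
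By concavity, $G(p+1/2)\ge(1-2p)G(1/2)$ and $G(p)\ge2p\,G(1/2)$. Therefore
\begin{equation}\label{eq:BI}
\rI(X;Y)\le4G(p).
\end{equation}

Now define $\xi_Y$. For $i\in B$, its $i^{\mathrm{th}}$ factor is the conditional law of $X_i$ given that $X_S=U$. For $i\in A$, it is the conditional law of $X_i$ given that $X_T=U'$. Given that $i\in B$, the set $S$ is distributed as $S_p\setminus\{i\}$, and similarly for $T$ given that $i\in A$. Hence the density $q_Y$ of $\xi_Y$ satisfies $-\E\log q_Y(X)=F'(p)$, by~\eqref{eq:Fprime}. Lemma~\ref{lem:err} and concavity give
\begin{equation}\label{eq:BE}
\Err=\rI+G'(p)\le\rI+G(p)/p.
\end{equation}
Thus $(1-p)\,\rI+p\,\Err\le\rI+G(p)\le5G(p)$.

\emph{The upper bound for $p\ge1/2$.} Use the decomposition just built for the parameter $1/2$. By~\eqref{eq:BI} and~\eqref{eq:BE}, its information and error are both at most $6G(1/2)$. By concavity this is at most $3G(p)/(1-p)$.

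\emph{The dependence on $p$.} For the two correlated signs of Subsection~\ref{subs:opt}, we have $\Sh_p=p(1-p)\DTC$. Fix $p$ and let $r\to0$. Any decomposition either has $(1-p)\,\rI\ge p\,\DTC$, or has $\Err\ge(1-o(1))\DTC$ by~\eqref{eq:bits}. So $\Theta_p\ge(1-o(1))\Sh_p/(1-p)$.
\end{proof}

Lemma~\ref{lem:part} converts the upper bounds in Theorem B into statements about partitions, at the same logarithmic cost as before.

\section{Gibbs measures and the width of their gradients}\label{sec:C}

In this section $\mu$ is the Gibbs measure~\eqref{eq:Gibbs}. For an additively separable function $g$, put
\[\Lambda(g):=\log\int\re^g\,\dd\lambda\qquad\hbox{and}\qquad\ell_g:=g-\Lambda(g)=\log\frac{\dd\xi_g}{\dd\lambda}.\]
Abbreviate $\nabla f(x,\,\cdot\,)$ to $g^x$. As observed in~\cite{Aus19}, the $i^{\mathrm{th}}$ factor of $\xi_{g^x}$ is the conditional law of $X_i$ given that $X_{-i}=x_{-i}$. Therefore
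\begin{equation}\label{eq:DTCGibbs}
\DTC(\mu)=\E\,\ell_{g^X}(X)-\rD(\mu\,\|\,\lambda).
\end{equation}

\subsection{A width for arbitrary product spaces}

Let $\widetilde X$ have an arbitrary law $\nu$ on $K$. Let $\zeta^\nu$ be the random product measure whose $i^{\mathrm{th}}$ factor is the conditional law of $\widetilde X_i$ given $\widetilde X_{<i}$. The chain rule reads
\begin{equation}\label{eq:chain}
\E\,\rD(\zeta^\nu\,\|\,\lambda)=\rD(\nu\,\|\,\lambda).
\end{equation}
Define the \textbf{martingale width} of the gradient by
\[w(f):=\sup_\nu\ \E\sup_{z\in K}\Big[g^z(\widetilde X)-\int g^z\,\dd\zeta^\nu\Big].\]
The bracket is a sum of martingale differences. It is continuous in $z$, so the inner supremum is measurable. Such quantities are familiar from the theory of sequential complexities~\cite{RST15}.

\begin{lem}\label{lem:regret}
Let $\rD(\nu\,\|\,\lambda)<\infty$, let $s\ge0$, and let $g_0$ be additively separable. Then
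\[\int\ell_{sg^x+g_0}(x)\,\nu(\dd x)\le\rD(\nu\,\|\,\lambda)+s\,w(f).\]
In particular, $\DTC(\mu)\le w(f)$.
\end{lem}

\begin{proof}
Apply~\eqref{eq:DV} to the random function $g:=sg^{\widetilde X}+g_0$ and the random measure $\zeta^\nu$. It gives
\[\ell_g(\widetilde X)\le g(\widetilde X)-\int g\,\dd\zeta^\nu+\rD(\zeta^\nu\,\|\,\lambda).\]
Take expectations and use~\eqref{eq:chain}. The contribution of $g_0$ is a sum of martingale differences, so it has mean zero. The last assertion follows from~\eqref{eq:DTCGibbs}, taking $\nu=\mu$, $s=1$ and $g_0=0$.
\end{proof}

The next lemma is a symmetrization argument of a standard kind (compare~\cite{RST15,Mau16}). Together with Lemma~\ref{lem:regret}, it proves part (a) of Theorem C.

\begin{lem}\label{lem:width}
In case (G) we have $w(f)\le\sqrt{2\pi}\,W$, and in case (R) we have $w(f)\le2W$.
\end{lem}

\begin{proof}
Let $N$ be $\sqrt{2\pi}$ times a standard Gaussian vector in $\R^d$ in case (G), and twice a vector of independent uniform signs in case (R). Let $\epsilon$ be a uniform sign and let $\psi:\R^d\to\R$ be convex and Lipschitz. We claim that $\E\psi(\epsilon u)\le\E\psi(N)$ whenever $u$ has norm at most $2$, using the norm of the relevant case.

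The left-hand side is convex in $u$, so it suffices to consider extreme points of that ball. If $u$ is extreme, then $\E[N\,|\,\mathrm{sgn}\langle N,u\rangle]$ has the law of $\epsilon u$ in both cases. The claim follows from Jensen's inequality.

Now fix $\nu$ and let $M_i:=\phi_i(\widetilde X_i)-\E[\phi_i(\widetilde X_i)\,|\,\widetilde X_{<i}]$. Given $\widetilde X_{<i}$, let $X_i'$ be an independent copy of $\widetilde X_i$. The difference $\phi_i(\widetilde X_i)-\phi_i(X_i')$ is conditionally symmetric and has norm at most $2$, so
\[\E[\psi(M_i)\,|\,\widetilde X_{<i}]\le\E\big[\psi\big(\phi_i(\widetilde X_i)-\phi_i(X'_i)\big)\,\big|\,\widetilde X_{<i}\big]\le\E\psi(N).\]
By~\eqref{eq:features}, the expectation in the definition of $w(f)$ is $\E\sup_{v\in V}\sum_i\langle v_i,M_i\rangle$. This supremum is convex and Lipschitz in each $M_i$. So we may replace $M_n,M_{n-1},\dots,M_1$ in turn by independent copies of $N$ without decreasing the expectation.
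\end{proof}

\subsection{Partitions according to the gradient}

Austin's proof charges for the diameter of each part linearly. The next proposition charges instead for the second difference
\[\Delta(g,g'):=\Lambda(2g-g')-2\Lambda(g)+\Lambda(g'),\]
which is quadratic in $g-g'$. The price is one copy of the width.

\begin{prop}\label{prop:quad}
Let $\cP$ be a finite measurable partition of $K$, let $P(x)$ be the part containing $x$, and let $g_P$ be additively separable for each $P$. Then
\[2\,\DTC(\mu)+\sum_P\mu(P)\,\rD(\mu_{|P}\,\|\,\xi_{g_P})\le2\,\rH_\mu(\cP)+2w(f)+\E\,\Delta\big(g^X,g_{P(X)}\big).\]
\end{prop}

\begin{proof}
Let $\Err$ denote the sum on the left, which is finite. Lemma~\ref{lem:err} and~\eqref{eq:DTCGibbs} give
\begin{equation}\label{eq:quad1}
\Err=\rH_\mu(\cP)-\DTC(\mu)+\E\big[\ell_{g^X}(X)-\ell_{g_{P(X)}}(X)\big].
\end{equation}
Directly from the definitions,
\[2(\ell_g-\ell_{g'})=(\ell_{2g-g'}-\ell_{g'})+\Delta(g,g').\]
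Lemma~\ref{lem:regret}, with $\nu=\mu_{|P}$, $s=2$ and $g_0=-g_P$, shows that
\[\int\big(\ell_{2g^x-g_P}(x)-\ell_{g_P}(x)\big)\,\mu_{|P}(\dd x)\le\rD(\mu_{|P}\,\|\,\xi_{g_P})+2w(f).\]
So the expectation in~\eqref{eq:quad1} is at most $\frac12\Err+w(f)+\frac12\E\Delta(g^X,g_{P(X)})$. Rearranging completes the proof.
\end{proof}

To choose the partition we use two results about a bounded subset $T$ of a Euclidean space. Sudakov's minoration~\cite[Theorem 3.18]{LT91} says that $T$ can be covered by at most $\exp(C\,\GW(T)^2/r^2)$ balls of any given radius $r>0$. The theorem of Bednorz and Lata{\l}a~\cite[Theorem 1.1]{BL14} says that $T\subseteq T_1+T_2$ for some sets with $\sup_{t\in T_1}\|t\|_1\le C\,\RW(T)$ and $\GW(T_2)\le C\,\RW(T)$.

\begin{proof}[Proof of Theorem C, part (b)]
If $W=0$ then $V$ is a single point, $\mu=\xi_{g^x}$ for every $x$, and the trivial partition works. Otherwise we may assume that $h\le W$, since the result for $h=W$ implies the result for larger $h$.

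By the two results just quoted, there are at most $\re^h$ points $u_j\in(\R^d)^n$ such that every $v\in V$ can be written as
\[v=u_j+t'+t'',\qquad\|t'\|_1\le CW,\quad\|t''\|_2^2\le CW^2/h,\]
for some $j$, with $t'=0$ in case (G). Assign $x$ to the first $j$ that works for $v(x)$. This defines a measurable partition. To its $j^{\mathrm{th}}$ part attach the function $y\mapsto\sum_i\langle u_{j,i},\phi_i(y_i)\rangle$.

For $u\in(\R^d)^n$, write $\Lambda(u)$ for the value of $\Lambda$ at $y\mapsto\sum_i\langle u_i,\phi_i(y_i)\rangle$. The second derivative of $\Lambda$ in a direction $t$ is a sum of variances of the functions $\langle t_i,\phi_i\rangle$, so it is at most $\|t\|_2^2$. In case (R), $\Lambda$ is also $1$-Lipschitz for $\|\cdot\|_1$. Since $\Delta$ is unchanged by adding constants to its arguments, we obtain, with $v=v(x)$,
\[\Delta(g^x,g_{P(x)})=\Lambda(v+t'+t'')-2\Lambda(v)+\Lambda(v-t'-t'')\le2\|t'\|_1+\|t''\|_2^2.\]
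Proposition~\ref{prop:quad} and Lemma~\ref{lem:width} now bound the error by $2h+CW+CW^2/h$. The transportation bound follows from~\eqref{eq:Marton}.
\end{proof}

\subsection{Matching lower bounds}

Both examples for part (c) have the same shape. Let $n=km$, divide the coordinates of $\{-1,1\}^n$ into $k$ blocks of size $m$, and let $U_j$ be $m^{-1/2}$ times the sum of the $j^{\mathrm{th}}$ block. Put
\[f:=\sum_{j=1}^k\Psi(U_j)\]
for a smooth even function $\Psi$. The blocks are independent under $\mu$, and $k$ is arbitrary.

For $i$ in block $j$, the mean value theorem shows that $v_i(x)$ differs from $m^{-1/2}\Psi'(U_j)$ by at most $2\|\Psi''\|_\infty/m$. Hence
\begin{equation}\label{eq:exwidth}
\GW(V\cup\{0\})\le k\big(\|\Psi'\|_\infty+2\|\Psi''\|_\infty\big).
\end{equation}

Given a decomposition, let $\zeta_y$ be the product of the marginals of $\mu_y$. The $\dbar$-distance between two product measures is the average total variation distance between their marginals. So $\dbar(\xi_y,\zeta_y)\le\dbar(\mu_y,\xi_y)$, and hence $\dbar(\mu_y,\zeta_y)\le2\dbar(\mu_y,\xi_y)$. The function $\Phi:=\frac1k\sum_j|U_j|$ is $2\sqrt m$-Lipschitz for the normalized Hamming metric, so
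\begin{equation}\label{eq:test}
\E\,\dbar(\mu_Y,\xi_Y)\ge\frac1{4\sqrt m}\,\Big|\int\Phi\,\dd\mu-\E\int\Phi\,\dd\zeta_Y\Big|.
\end{equation}
The first example makes $\Phi$ smaller than high-entropy products allow. The second makes it larger than products can match unless $Y$ reveals the signs of the blocks.

\begin{lem}\label{lem:ex1}
Let $m\ge1830$ be even and let $\Psi(u):=-\sqrt{1+900u^2}$. If $\rI\le n/10$, then $\E\,\dbar(\mu_Y,\xi_Y)\ge1/(40\sqrt m)$.
\end{lem}

\begin{proof}
Since $30|u|\le-\Psi(u)\le1+30|u|$, the law of a block is at most $\re$ times the Gibbs measure $\mu'$ with potential $-30|U_j|$. Under $\lambda$, the probability that the block sum equals $s\in2\mathbb{Z}$ is non-increasing in $|s|$. So, with $b:=30/\sqrt m$, the mean absolute block sum under $\mu'$ is at most
\[\frac{\sum_{s\in2\mathbb{Z}}|s|\re^{-b|s|}}{\sum_{s\in2\mathbb{Z}}\re^{-b|s|}}=\frac2{\sinh2b}\le\frac1b.\]
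Thus $\int\Phi\,\dd\mu\le\re/30<1/10$.

Since $f\le0$, Jensen's inequality gives $\rD(\mu\,\|\,\lambda)\le-\log\int\re^f\,\dd\lambda\le-\int f\,\dd\lambda\le31k$. Put $m_i:=\E[X_i\,|\,Y]$. By Pinsker's inequality and the superadditivity of divergence from a product,
\[\sum_i\E m_i^2\le2\,\E\,\rD(\mu_Y\,\|\,\lambda)=2\,\rI+2\,\rD(\mu\,\|\,\lambda)\le n/4.\]

Given $Y$, take two independent samples from $\zeta_Y$, and let $R_j$ be the number of coordinates in block $j$ at which they differ. Its conditional mean is the sum of $(1-m_i^2)/2$ over the block. Given the set of these coordinates, the two block sums differ by twice a sum of $R_j$ independent uniform signs. By Khintchine's inequality, such a sum of signs has mean absolute value at least $\sqrt{R_j/3}\ge R_j/\sqrt{3m}$. The triangle inequality therefore gives $\int|U_j|\,\dd\zeta_Y\ge\E[R_j\,|\,Y]/(\sqrt3\,m)$. Averaging,
\[\E\int\Phi\,\dd\zeta_Y\ge\frac{3/4}{2\sqrt3}>\frac15.\]
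Now apply~\eqref{eq:test}.
\end{proof}

\begin{lem}\label{lem:ex2}
Let $m$ be odd, let $24\le a\le\sqrt m$, and let $\Psi(u):=a\sqrt{1+u^2}$. If $\rI\le k/1800$, then $\E\,\dbar(\mu_Y,\xi_Y)\ge a/(48\sqrt m)$.
\end{lem}

\begin{proof}
Write $U$ for one of the $U_j$. Let $D\ge0$ be the divergence of the law of its block from the uniform measure, and let $\sigma^2:=\E U^2$. We have $a|u|\le\Psi(u)\le a|u|+a$, and $\log\cosh t\ge t^2/3$ for $|t|\le1$. Hence
\[\E\Psi(U)-D=\log\int\re^{\Psi(U)}\,\dd\lambda\ge m\log\cosh(a/\sqrt m)\ge a^2/3.\]
It follows that $\E|U|\ge a/3-1$ and $D\le a\sigma+a$. Since $\int\re^{U^2/4}\,\dd\lambda\le\sqrt2$, inequality~\eqref{eq:DV} gives $\sigma^2/4\le a\sigma+a+1$. Therefore $\sigma\le5a$.

The sign of $U$ is uniform and independent of $|U|$. So the Cauchy--Schwarz and Pinsker inequalities give
\[\E\big|\E[U\,|\,Y]\big|\le\E\Big[|U|\cdot\big|\E[\mathrm{sgn}\,U\,|\,Y,|U|]\big|\Big]\le\sigma\sqrt{2\,\rI(\mathrm{sgn}\,U;Y,|U|)}\le5a\sqrt{2\,\rI(U;Y)}.\]
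The blocks are independent, so $\sum_j\rI(U_j;Y)\le\rI\le k/1800$. Hence the average over $j$ of $\E|\E[U_j\,|\,Y]|$ is at most $a/6$. Under $\zeta_Y$, the variable $U_j$ has mean $\E[U_j\,|\,Y]$ and variance at most $1$, so $\E\int\Phi\,\dd\zeta_Y\le a/6+1$. The difference in~\eqref{eq:test} is thus at least $a/6-2\ge a/12$.
\end{proof}

\begin{proof}[Proof of Theorem C, part (c)]
In Lemma~\ref{lem:ex1}, let $m$ be the least even integer with $m\ge1830/\gamma$. By~\eqref{eq:exwidth} the width is at most $1830k\le\gamma n$, and we obtain the lower bound $c\sqrt\gamma$.

For the second example, when $\eps$ is small enough we can choose an odd $m\ge576$ between $1/(3600\eps)$ and $1/(1800\eps)$. Then $\eps n\le k/1800$. If $\gamma m<72$, then $\gamma/\sqrt\eps\le C\sqrt\gamma$ and the first example suffices. Otherwise apply Lemma~\ref{lem:ex2} with $a:=\min\{\sqrt m,\gamma m/3\}$. The width is at most $3ak\le\gamma n$, and we obtain the lower bound $c\min\{1,\gamma/\sqrt\eps\}$.

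The better of the two examples proves the transportation bound, and~\eqref{eq:Marton} turns it into the bound on $\Err$.
\end{proof}

\section{The Gaussian logarithmic Sobolev inequality}\label{sec:D}

In this section $X\sim\mu$ is a random vector in $\R^d$ as in Theorem D. It has a finite second moment, because $\rD(\mu\,\|\,\cG)<\infty$. We introduce a product structure by writing $X$ as a sum of $n$ small increments. These are the increments of the F\"ollmer process used in~\cite{ELS20}, but we need no stochastic calculus.

\begin{prop}\label{prop:gauss}
For every $\eta>0$ there is a random vector $M$, coupled to $X$, such that $\E[X\,|\,M]=M$,
\[\rI(X;M)\le\df(\mu)\qquad\hbox{and}\qquad\E\,\rD(\mu_M\,\|\,\cG_M)\le\df(\mu)+\eta,\]
where $\mu_M$ is the law of $X$ given $M$.
\end{prop}

\begin{proof}
Let $\kappa$ be the centred Gaussian measure with covariance $\mathrm{Id}/n$, and let $\rho_n:=\dd\mu/\dd\cG$. Let $Z=(Z_1,\dots,Z_n)$ have density $\rho_n(z_1+\dots+z_n)$ with respect to $\kappa^{\times n}$. Then $Z$ is exchangeable, we may take $X=\sum_iZ_i$, and the law of $Z$ has divergence $\rD(\mu\,\|\,\cG)$ from $\kappa^{\times n}$.

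For $1\le i<n$, the density of $Z_{\le i}$ is $\rho_i(z_1+\dots+z_i)$, where
\[\rho_i(s):=\int\rho_{i+1}(s+z)\,\kappa(\dd z).\]
This function is finite everywhere and smooth, since it is the convolution of $\rho_n\in L^1(\cG)$ with a Gaussian of covariance $(1-i/n)\mathrm{Id}$. Put
\[a_i:=\E\,\rD\big(\mathrm{law}(Z_i\,|\,Z_{<i})\,\|\,\kappa\big)\qquad\hbox{and}\qquad m_i(Z_{<i}):=\E[Z_i\,|\,Z_{<i}],\]
so that $\sum_ia_i=\rD(\mu\,\|\,\cG)$. The logarithmic Sobolev inequality for $\kappa$ gives
\[a_i\le\frac1{2n}\,\E\big|\nabla\log\rho_i(Z_1+\dots+Z_i)\big|^2.\]
For $i=n$, the right-hand side is $J/2n$. For $i<n$, differentiating the Gaussian kernel in the formula for $\rho_i$ shows that $\nabla\log\rho_i(Z_1+\dots+Z_i)=n\,m_{i+1}(Z_{\le i})$. Thus
\begin{equation}\label{eq:ai}
a_n\le\frac J{2n}\qquad\hbox{and}\qquad a_i\le\frac n2\,\E|m_{i+1}|^2\quad(1\le i<n).
\end{equation}
By exchangeability, $\DTC(Z)=na_n-\rD(\mu\,\|\,\cG)\le\df(\mu)$.

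Let $Y$ be the result of one sweep from $Z$, so that $\rI(Z;Y)\le\df(\mu)$ by Lemma~\ref{lem:sweep}. This time let $\xi_y$ be the product of the translates of $\kappa$ by the vectors $m_i(y_{<i})$. Its density satisfies
\[\log q_y(z)=\sum_i\Big(n\langle m_i(y_{<i}),z_i\rangle-\frac n2|m_i(y_{<i})|^2\Big).\]
By Lemma~\ref{lem:sweep} again, $\E\log q_Y(Z)=\frac n2\sum_i\E|m_i|^2$. Now Lemma~\ref{lem:err} and~\eqref{eq:ai} give
\[\Err\le\df(\mu)+\sum_ia_i-\frac n2\sum_i\E|m_i|^2\le\df(\mu)+a_n\le\df(\mu)+\frac J{2n}.\]
Choose $n$ with $J/2n\le\eta$.

Summing the coordinates pushes $\xi_y$ forward to a translate of $\cG$, and does not increase divergences. If a measure $\mu'$ on $\R^d$ has mean $m$, then
\begin{equation}\label{eq:pyth}
\rD(\mu'\,\|\,\cG_{m'})=\rD(\mu'\,\|\,\cG_m)+\tfrac12|m-m'|^2.
\end{equation}
So we may replace that translate by $\cG_M$, where $M:=\E[X\,|\,Y]$. Finally, conditioning on $M$ rather than $Y$ increases neither the information nor the average divergence.
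\end{proof}

It remains to make $M$ discrete. Proposition~\ref{prop:SFRL} does this at the cost of an additive constant, and the next lemma removes that constant.

\begin{lem}\label{lem:quant}
Let $M$ and $M'$ be identically distributed in $\R^d$, with $\rI(M;M')\le\eta$ and $\E|M-M'|^2\le\eta$ for some $\eta>0$. Then there is a countably-valued function $Q$ of $M$ whose Shannon entropy $\rH(Q)$ satisfies
\[\rH(Q)+\E|M-Q|^2\le C\eta.\]
\end{lem}

\begin{proof}
For any pair $(M,M')$, identically distributed or not, fixing a good value of $z$ in Proposition~\ref{prop:SFRL} gives a function $Q$ of $M$ with
\begin{equation}\label{eq:crude}
\rH(Q)+\E|M-Q|^2\le2\,\rI(M;M')+4+\E|M-M'|^2.
\end{equation}
This suffices if $\eta\ge1/100$. So assume that $\eta<1/100$, and put $L:=\log(1/\eta)$.

Let $\nu$ be the law of $M$. The law of $(M,M')$ has divergence at most $\eta$ from $\nu\times\nu$. Apply~\eqref{eq:DV} to the function $-\min\{|m-m'|^2,1\}$, and use that $\re^{-t}\le1-t/2$ on $[0,1]$. This gives
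\[\int\min\{|m-m'|^2,1\}\,\dd(\nu\times\nu)\le4\eta.\]
After a translation we may therefore assume that $\E\min\{|M|^2,1\}\le4\eta$.

The event $A:=\{|M|>1,\ |M'|>1\}$ then has $\nu\times\nu$-measure at most $16\eta^2$. Applying~\eqref{eq:DV} to $L1_A$ gives
\[L\,\mathbb{P}(A)\le\eta+\log(1+16\eta^2\re^L)\le17\eta.\]
By considering separately the cases $|M|\le2$ and $|M|>2$, we see that
\[\min\{|M|^2,L\}\le4\min\{|M|^2,1\}+4|M-M'|^2+L1_A.\]
Hence $\E\min\{|M|^2,L\}\le37\eta$.

Let $B:=\{|M|^2>L\}$ and $\theta:=\mathbb{P}(B)$, so that $\theta\le37\eta/L<1$. The function $t(1+\log(1/t))$ is increasing on $(0,1]$, so
\[\rH(1_B)\le\theta\big(1+\log(1/\theta)\big)\le\frac{37\eta}L(1+\log L+L)\le74\eta.\]
Set $Q:=0$ outside $B$, which contributes at most $37\eta$ to $\E|M-Q|^2$. If $\theta>0$, define $Q$ on $B$ by applying~\eqref{eq:crude} to the law of $(M,M')$ conditioned on $B$. Since $B$ is determined by $M$, the chain rule gives $\theta\,\rI(M;M'\,|\,B)\le\eta$. Also $\theta\,\E[|M-M'|^2\,|\,B]\le\eta$. Altogether,
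\[\rH(Q)+\E|M-Q|^2\le74\eta+37\eta+2\eta+4\theta+\eta\le C\eta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem D]
Write $\delta:=\df(\mu)$. If $\delta=0$, then $\mu$ is a translate of $\cG$ by Carlen's theorem~\cite{Car91}, and we take $\pi$ to be a point mass. Otherwise take $M$ from Proposition~\ref{prop:gauss} with $\eta=\delta$, and let $\nu$ be its law. Let $M'$ be a conditionally independent copy of $M$ given $X$. Then $\rI(M;M')\le\rI(M;X)\le\delta$.

Put $U:=M'-M$. Since $(X,M,M')$ and $(X,M',M)$ have the same law,
\[2\,\E\langle U,X-M\rangle=\E\langle U,X-M\rangle-\E\langle U,X-M'\rangle=\E|U|^2.\]
Compare the law of $(M,M',X)$ with the measure $\nu(\dd m)\,\nu(\dd m')\,\cG_m(\dd x)$. By the chain rule, its divergence from that measure is
\[\E\,\rD(\mu_M\,\|\,\cG_M)+\rI(M';X,M)=\E\,\rD(\mu_M\,\|\,\cG_M)+\rI(M';X)\le3\delta.\]
Under that measure, the exponential of $\frac12\langle U,X-M\rangle-\frac18|U|^2$ has mean one. So~\eqref{eq:DV} gives $\frac18\E|U|^2\le3\delta$.

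Apply Lemma~\ref{lem:quant} with $\eta=24\delta$, and let $\pi$ be the law of $Q$. Then $\rH(\pi)\le C\delta$, and~\eqref{eq:pyth} gives
\[\E\,\rD(\mu_M\,\|\,\cG_Q)\le2\delta+\tfrac12\E|M-Q|^2\le C\delta.\]
Since $\mu=\E\mu_M$ and $\pi\ast\cG=\E\cG_Q$, the bound on $\rD(\mu\,\|\,\pi\ast\cG)$ follows from joint convexity. The bound on $\mathrm{W}_2^2$ follows from its joint convexity and Talagrand's inequality $\mathrm{W}_2^2(\mu',\cG_m)\le2\,\rD(\mu'\,\|\,\cG_m)$~\cite{Tal96}.
\end{proof}

\section{Approximation of partition functions}\label{sec:Z}

The martingale width also controls the mean-field approximation. With Lemma~\ref{lem:width}, the next proposition extends Augeri's dimension-free bound~\cite{Aug21} from the cube to general product spaces, with an explicit constant.

\begin{prop}
Any bounded continuous function $f:K\to\R$ satisfies
\[\log\int\re^f\,\dd\lambda\le\sup_\xi\Big[\int f\,\dd\xi-\rD(\xi\,\|\,\lambda)\Big]+w(f),\]
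where $\xi$ ranges over product measures on $K$.
\end{prop}

\begin{proof}
For a point $x$ and a product measure $\zeta=\prod_i\zeta_i$, let $\zeta_t:=\prod_i((1-t)\zeta_i+t\delta_{x_i})$. By multilinearity,
\[\frac{\dd}{\dd t}\int f\,\dd\zeta_t=\int\Big[g^z(x)-\int g^z\,\dd\zeta\Big]\,\zeta_t(\dd z).\]
Integrating over $0\le t\le1$ gives
\[f(x)\le\int f\,\dd\zeta+\sup_z\Big[g^z(x)-\int g^z\,\dd\zeta\Big].\]
Let $X$ be drawn from the Gibbs measure $\mu$, and take $x=X$ and $\zeta=\zeta^\mu$. By~\eqref{eq:chain},
\[\log\int\re^f\,\dd\lambda=\E f(X)-\rD(\mu\,\|\,\lambda)\le\E\Big[\int f\,\dd\zeta^\mu-\rD(\zeta^\mu\,\|\,\lambda)\Big]+w(f).\qedhere\]
\end{proof}

For comparison with~\cite[Proposition 5.1]{Aus19}, suppose that $f$ is $L$-Lipschitz for the averaged metric on $K$, and that its gradients are covered by at most $\re^{\eps n}$ sets of uniform diameter less than $\delta n$. Choose one gradient from each set. Each martingale difference in the definition of $w(f)$ ranges over an interval of length at most $L/n$. So the Azuma--Hoeffding inequality gives
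\[w(f)\le2\delta n+L\sqrt{\eps/2}.\]
The error term in~\cite{Aus19} under these hypotheses is $(\eps+\delta)n+L\sqrt{(\eps+\delta)/2}$.

\end{document}
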